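\documentclass{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{mainquestion}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{rmknonum}{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Tor}{Tor}

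\title{Hilbert's third problem in even-dimensional Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that volume and the Dehn invariants classify Euclidean polytopes up
  to scissors congruence in every even dimension, and we compute the homology of
  the Euclidean Dehn complex in these dimensions.  In odd dimensions the same
  classification holds after taking the product with an interval, and it holds
  outright for polytopes with algebraic facet normals.  For spherical and
  hyperbolic geometry over the real algebraic numbers, we show that the
  homomorphisms of Campbell and Zakharevich from group homology to the homology
  of the Dehn complex are rational isomorphisms at every term of that complex.
\end{abstract}

\maketitle

\section*{Introduction}

Two polytopes are \textsl{scissors congruent} if one can be cut into finitely
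many polytopes which can be moved by isometries and reassembled into the other.
Hilbert's third problem asked whether volume is the only obstruction to this in
three-dimensional Euclidean space.  Dehn found a second obstruction, built from
edge lengths and dihedral angles.  Sydler \cite{sydler} proved that there is no
third, and Jessen \cite{jessen68,jessen72} extended his theorem to dimension
$4$.  Dehn's construction makes sense in all dimensions and in all three
classical geometries \cite{sah}, which leads to the generalized Hilbert's third
problem:

\begin{mainquestion}[Dupont--Sah \cite{ds82}]
  Let $X$ be a Euclidean, spherical or hyperbolic space.  Must two polytopes in
  $X$ with equal volumes and equal Dehn invariants be scissors congruent?
\end{mainquestion}

Goncharov \cite{goncharov} iterated the Dehn invariant to obtain a complex
$\cP_*(X)$ whose first term is the scissors congruence group $\cP(X)$.  He
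conjectured that its homology is given by algebraic $K$-theory in the spherical
and hyperbolic cases, and by the K\"ahler differentials
$\Omega^i=\Omega^i_{\R/\Q}$, for $0\le i<n$, when $X$ is the Euclidean space
$E^{2n-1}$.  For spherical and hyperbolic $X$, Campbell and Zakharevich
\cite[Theorems A and B]{cz}, building on work of Cathelineau \cite{cathelineau},
construct homomorphisms $\theta$ from the twisted homology of the isometry group
$I(X)$ to the homology of $\cP_*(X)$.  They show that $\theta$ is a rational
isomorphism at the last two terms of the complex.  They also reduce the
hyperbolic case of the Question to two open statements: the surjectivity of
$\theta$ at the first term, and the injectivity of a Cheeger--Chern--Simons
class.  They leave Euclidean geometry for future work.  There, to our knowledge,
the Question has been open in every dimension above $4$.

In this paper we obtain unconditional answers.  Let $\cS_n$ be the rationalized
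scissors congruence group of $S^{2n-1}$ modulo suspensions, with $\cS_0=\Q$.
For a face $F$ of a polytope $P$, let $\angle(F,P)$ be the spherical polytope
formed by the unit vectors normal to $F$ which point into $P$.  For
$P\subseteq E^d$ and $1\le q\le d$ with $d-q=2n$ even, put
\[D_q(P)=\sum_{\dim F=q}\vol(F)\otimes[\angle(F,P)]\ \in\ \R\otimes\cS_n.\]
Thus $D_d$ is the volume.  The other $D_q$ are obtained from the Dehn invariants
of \cite{sah,ds82,goncharov} by replacing the class of each face by its volume.

\begin{maintheorem}\label{main:a}
  Let $P$ and $Q$ be polytopes in $E^d$.  Then $D_q(P)=D_q(Q)$ for all $q$ if
  and only if
  \begin{enumerate}
  \item $P$ and $Q$ are scissors congruent, when $d$ is even;
  \item $P\times[0,1]$ and $Q\times[0,1]$ are scissors congruent, when $d$ is
    odd;
  \item $P$ and $Q$ are scissors congruent, when $d$ is arbitrary and every
    facet of $P$ and of $Q$ has a normal vector with algebraic coordinates.
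  \end{enumerate}
\end{maintheorem}

We can also say which values the invariants take.  Let $\cP^q(E^d)$ be the
subgroup of $\cP(E^d)$ on which dilation by $2$ acts as $2^q$; the group
$\cP(E^d)$ is the direct sum of these.  For an angle $\alpha$ write
$\eta(\alpha)=\cos\alpha\,d(\sin\alpha)-\sin\alpha\,d(\cos\alpha)\in\Omega^1$,
and define
\[\nabla:\Omega^i\otimes\cS_n\to\Omega^{i+1}\otimes\cS_{n-1},\qquad
  \omega\otimes[C]\mapsto\sum_{e\text{ edge of }C}
  \omega\wedge\eta(\mathrm{length}(e))\otimes[\angle(e,C)].\]

\begin{maintheorem}\label{main:b}
  For $q\geq2$ and $n\geq 0$ the sequence
  \[0\to\cP^q(E^{q+2n})\xrightarrow{D_q}\R\otimes\cS_n\xrightarrow{\nabla}
    \Omega^1\otimes\cS_{n-1}\xrightarrow{\nabla}\cdots\xrightarrow{\nabla}
    \Omega^n\to0\]
  is exact.  For $q=1$ it is exact except possibly at $\cP^1(E^{2n+1})$.  The
  homology groups of the Dehn complex $\cP_*(E^{2n})$, listed from its first
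  term to its last, are $\R,\Omega^1,\ldots,\Omega^{n-1}$.
\end{maintheorem}

For $n=1$ this is the exact sequence of Sydler and Jessen.  The last statement
is the even-dimensional form of Goncharov's Euclidean conjecture.  In the other
two geometries we determine $\theta$ at every term, provided that the polytopes
have algebraic vertices.

\begin{maintheorem}\label{main:c}
  Let $k$ be the field of real algebraic numbers, and let $X$ be $S^d_k$ with
  $d$ odd, or $\cH^d_k$.  Then $\cP_*(X)_\Q$ is exact except at its first term,
  $H_i(I(X);\Q^\sigma)=0$ for $i<d$, and
  \[\theta:H_d(I(X);\Q^\sigma)\to\ker D\]
  is an isomorphism, where $D$ is the Dehn invariant on $\cP(X)_\Q$.  If
  $d=2n-1$ then
  \[\ker D\cong\big(K_{2n-1}(\bar\Q)\otimes(\Q^\sigma)^{\otimes n}\big)^{\pm},\]
  with sign $+$ for the sphere and $-$ for hyperbolic space.  If $X=\cH_k^{2n}$
  then $\ker D\cong\Q$ and volume is injective on it.
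\end{maintheorem}

\begin{rmknonum}
  We do not answer the Question in full.  In Euclidean geometry what remains is
  exactly the injectivity of $D_1$ on $\cP^1(E^d)$ for odd $d\ge5$.  By
  Theorem~\ref{main:a} this is equivalent to being able to cancel a factor of
  $[0,1]$.  Sydler's theorem is the case $d=3$; we neither use nor reprove it.
  We prove nothing new about $\theta$ over $\R$, or about the injectivity of
  volume in odd-dimensional spherical and hyperbolic geometry.
\end{rmknonum}

\subsection*{Outline of the proof of Theorem~\ref{main:a}}

By the work of Jessen--Thorup, Sah and Dupont on translational scissors
congruence, $\cP^{d-m}(E^d)$ is the group of $O(d)$-coinvariants of a space
$Z_m(\R^d)$ of balanced $m$-dimensional fans.  We fix $m$ and let $d$ grow.

The main new step is to show that the coinvariants stop changing at $d=m+2$.  We
deduce this from a statement about $GL(d)$: a certain complex $C^m(\R^d)$ has no
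homology below degree $d-1$ (Theorem~\ref{thm:conn}).  This complex is a form of
the chain complex of the Ronan--Smith sheaf \cite{ronansmith} of $\Lambda^m\R^d$
on the Tits building.  The usual Solomon--Tits induction falls one degree short,
and we gain that degree with a finite difference argument.  One step of it uses
torus-stable ideals in a group ring, as Putman and Snowden \cite{putmansnowden}
do for the Steinberg module.

We then compute the coinvariants for $d=\infty$.  This requires the stable
homology of $O(d)$ with coefficients in exterior powers.  Stable computations of
this kind are due to Djament--Vespa \cite{dv} and Djament \cite{djament}, and
Hochschild homology was brought into the subject by Dupont and Sah \cite{ds90}.
We claim no novelty for that input (Proposition~\ref{prop:stable}), but we prove
it because we need its multiplicative structure.

Theorems~\ref{main:a}(3) and~\ref{main:c} use instead the cohomology of groups
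over number fields.  Kupers, Rudenko and Sierra \cite{krs} have used the same
input to prove an analogue of Theorem~\ref{main:c} for general linear groups.

\subsection*{Organization}

Section~\ref{sec:fans} introduces balanced fans and states
Theorem~\ref{thm:conn}.  Section~\ref{sec:stable} computes the stable Dehn
invariant.  Section~\ref{sec:euclid} proves Theorem~\ref{main:b} and the first
two parts of Theorem~\ref{main:a}.  Section~\ref{sec:alg} treats algebraic
polytopes.  Section~\ref{sec:proof} proves Theorem~\ref{thm:conn}, and does not
depend on Sections~\ref{sec:stable}--\ref{sec:alg}.

\subsection*{Notation and conventions}

Groups are discrete unless we speak of continuous cohomology, and $M_G$ denotes
coinvariants.  An isometry acts on $\Q^\sigma$ by its effect on orientation, and
complex conjugation acts on it by $-1$.  The superscript $\pm$ denotes an
eigenspace of complex conjugation.  We take $I(\cH^d)=O^+(d,1)$.  Tensor
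products of real vector spaces are over $\R$ unless marked otherwise, and tensor
products with $\cS_n$ are over $\Q$.

The sum $\cS=\bigoplus\cS_n$ is a commutative Hopf algebra.  Its product is the
orthogonal join, and its coproduct is the Dehn invariant
$[P]\mapsto\sum_F[F]\otimes[\angle(F,P)]$.  The same formula makes
$\bigoplus_d\cP(X^d)_\Q$ a right $\cS$-comodule in each geometry
\cite[Chapter 6]{sah}; see also \cite{kkmmw}.  The Dehn complex $\cP_*(X^d)_\Q$
is the part of total dimension $d$ in the cobar complex
$M\to M\otimes\cS_{>0}\to M\otimes\cS_{>0}^{\otimes2}\to\cdots$ of this comodule
$M$.  We include $\cP(\cH^0)=\Z$ in the hyperbolic comodule and omit $\cP(E^0)$
from the Euclidean one.

\section{Balanced fans and scissors congruence groups}\label{sec:fans}

In this section we put the translational theory into a form in which the
ambient space can vary.  Throughout, $V$ is a real vector space of dimension
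$d$.

\subsection{Steinberg modules}

Consider the real exterior algebra on symbols $[v]$, one for each line $\R v$ in
$V$, with the derivation $\partial[v]=1$.  The \emph{Orlik--Solomon algebra}
$A(V)$ is its quotient by the relations $\partial([v_1]\cdots[v_j])=0$ for
linearly dependent $v_1,\ldots,v_j$.  If $V\ne0$ it is acyclic, since
multiplication by any $[v]$ is a contraction.  We use three standard facts; see
\cite{orlikterao} and \cite[Chapter 3]{dupontbook}.
\begin{enumerate}
\item[(S1)] $A(V)=\bigoplus_{W\subseteq V}A_W$, where $A_W$ is spanned by the
  monomials formed from bases of $W$.  Sending a monomial to its apartment
  identifies $A_W$ with the Steinberg module of $W$, which lies in the span of
  the complete flags of $W$.
\item[(S2)] For a hyperplane $H\subset V$ we have
  $A(V)=A(H)\oplus\bigoplus_{\R v\not\subseteq H}[v]A(H)$, and each summand is
  isomorphic to $A(H)$.
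\item[(S3)] For $U\subseteq V$, keeping only the flags through $U$ gives a map
  $\delta_U:A(V)\to A_U\otimes A(V/U)$.  It sends $[v_1]\cdots[v_j]$ to
  $[v_1]\cdots[v_u]\otimes[\bar v_{u+1}]\cdots[\bar v_j]$ when the $v_i$ are
  independent and $v_1,\ldots,v_u$ span $U$.  It kills a monomial if no subset
  of its vectors spans $U$.
\end{enumerate}

\subsection{Balanced fans}

Regard $A(V)\otimes\Lambda V$ as a differential graded algebra, with $\Lambda V$
in degree $0$.  Write $\det W$ for the top exterior power of $W$, and put
$\cF(W)=A_W\otimes\det W$.

\begin{definition}
  Let $T^m(V)\subseteq A(V)\otimes\Lambda^mV$ be the subcomplex with
  \[T^m_j(V)=\bigoplus_{\dim W=j}A_W\otimes(\det W\wedge\Lambda^{m-j}V),
    \qquad 0\le j\le m.\]
  The space of \emph{balanced fans} $Z_m(V)$ is the space of cycles in the top
  term $T^m_m(V)=\bigoplus_{\dim W=m}\cF(W)$.
\end{definition}

Put $r(v)=[v]\otimes v$ and $r(0)=0$.  These elements commute, and they satisfy
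$r(v)^2=0$, $r(cv)=c\,r(v)$ and $\partial r(v)=v$.  The space $Z_1(V)$ is
spanned by the elements $r(v+w)-r(v)-r(w)$.  Products of balanced fans are
balanced.  For $m\ge d>0$ the complex $T^m(V)$ is acyclic, so $Z_m(V)=0$.

The next result is a dual form of the exact sequences of Lusztig and Dupont
\cite{lusztig,dupont82}.  It also follows from Lemma~\ref{lem:split} below.

\begin{proposition}\label{prop:lusztig}
  The complex $T^m(V)$ has homology only in degree $m$.  The same holds with
  $\R$ replaced by any subfield.
\end{proposition}

Now give $V$ an inner product.  A pointed convex polyhedral cone $C$ spanning
$W$ has a class $\langle C\rangle\in\cF(W)$.  This class is additive under
subdivision, and for the simplicial cone on $v_1,\ldots,v_m$ it equals
$r(v_1)\cdots r(v_m)/|v_1\wedge\cdots\wedge v_m|$.  In this way $\cF(W)$ is
identified with the group of polytopes in the unit sphere of $W$, modulo
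subdivision and suspensions, tensored with $\R$ \cite{dupont82}.  Hence
\[T^{2n}_{2n}(V)_{O(V)}=\cF(\R^{2n})_{O(2n)}=\R\otimes\cS_n\qquad(d\ge2n).\]
For a convex polytope $P\subseteq V$, with outer normal cones $N(F,P)$, put
\[h_m(P)=\sum_{\dim F=d-m}\vol(F)\,\langle N(F,P)\rangle.\]
The coefficients of the complete flags in $h_m(P)$ are the Hadwiger invariants
of $P$.

\begin{theorem}[Jessen--Thorup \cite{jt}, Sah \cite{sah}, Dupont \cite{dupont82}]
  \label{thm:hadwiger}
  The maps $h_m$ give an isomorphism from the scissors congruence group of $V$
  relative to translations onto $\bigoplus_{m=0}^{d-1}Z_m(V)$.
\end{theorem}

In \cite{dupont82} and \cite[Chapter 4]{dupontbook} the summand of weight
$q=d-m$ is written as the orientation twist of the space of cycles on flags
$U_q\subset\cdots\subset U_{d-1}$ with coefficients in $\Lambda^q_\R U_q$.
Orthogonal complements and the Hodge star turn that description into ours.

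Polarity of cones induces an involution of $\cF(W)$, since on flags it is given,
up to a fixed sign, by taking orthogonal complements.  It commutes with
isometries and with orthogonal joins, so it induces an algebra involution
$\vee$ of $\cS$.

\begin{corollary}\label{cor:dict}
  Let $m=d-q$, where $1\le q\le d$.
  \begin{enumerate}
  \item $\cP^q(E^d)\cong Z_m(\R^d)_{O(d)}$, and this is zero for odd $m$.
  \item For even $m$, the invariant $D_q$ is the map on coinvariants induced by
    $Z_m\subseteq T^m_m$, followed by $\vee$.
  \item Multiplication by $[0,1]$ corresponds to the inclusion
    $Z_m(\R^d)\subseteq Z_m(\R^{d+1})$.
  \item $Z_{d-1}(V)$ is spanned by products of $d-1$ elements of $Z_1(V)$.
  \end{enumerate}
\end{corollary}

\begin{proof}
  For (1), take coinvariants in Theorem~\ref{thm:hadwiger} and note that $-1$
  acts on $Z_m$ by $(-1)^m$.  For (2), the cone $N(F,P)$ is polar to
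  $\angle(F,P)$.  For (3), the faces $F\times\{0\}$ and $F\times\{1\}$ cancel
  because $r(-v)=-r(v)$.  For (4), let $P$ be a simplex, with outer normals
  $v_0,\ldots,v_d$ scaled so that $\sum v_i=0$.  Then the length of each edge is
  a fixed multiple of the norm of the wedge of the $d-1$ normals perpendicular
  to it.  So $h_{d-1}(P)$ is a multiple of $(\sum r(v_i))^{d-1}$.  Simplices
  generate the scissors congruence group, and (4) follows.
\end{proof}

\subsection{Stability}

For $W'\subseteq V$ let $W'^\circ\subseteq V^*$ be its annihilator.

\begin{definition}
  Let $C^m(V)\subseteq A(V)\otimes A(V^*)\otimes\Lambda^mV$ be the subcomplex
  \[C^m(V)=\bigoplus_{W\subseteq W'\subseteq V}C^m(V)_{W,W'},\qquad
    C^m(V)_{W,W'}=A_W\otimes A_{W'^\circ}\otimes
    (\det W\wedge\Lambda^{m-\dim W}W').\]
  The summand indexed by $(W,W')$ has degree $\dim W+\dim V/W'$.
\end{definition}

\begin{theorem}\label{thm:conn}
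  $H_j(C^m(V))=0$ for all $m$ and all $j\le d-2$.
\end{theorem}

We postpone the proof to Section~\ref{sec:proof}.

\begin{corollary}\label{cor:stability}
  The map $Z_m(\R^{d-1})_{O(d-1)}\to Z_m(\R^d)_{O(d)}$ is surjective for
  $d\ge m+2$ and bijective for $d\ge m+3$.
\end{corollary}

\begin{proof}
  The summands of $C^m(V)$ with a fixed $W'$ form
  $T^m(W')\otimes A_{W'^\circ}$.  By Proposition~\ref{prop:lusztig},
  $H_{m+i}(C^m(V))$ is therefore the $i$-th homology of
  \[\cdots\to\bigoplus_{\dim W'=d-2}Z_m(W')\otimes A_{W'^\circ}\to
    \bigoplus_{\dim H=d-1}Z_m(H)\to Z_m(V).\]
  So the last map is onto for $d\ge m+2$.  For $d\geq m+3$ its kernel is spanned
  by the differences between the copies of an element $z\in Z_m(H\cap H')$ in
  the summands $H$ and $H'$.  Such a difference vanishes in the
  $O(V)$-coinvariants, because a rotation about $H\cap H'$ carries $H$ to $H'$.
  Finally, the coinvariants of $\bigoplus_HZ_m(H)$ are
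  $Z_m(\R^{d-1})_{O(d-1)}$.
\end{proof}

\section{The stable Dehn invariant}\label{sec:stable}

In this section $V=\bigcup_d\R^d$ and $O=\bigcup_dO(d)$.  An isometric
embedding $V\to V$ agrees on each finite-dimensional subspace with an element of
$O$, so it induces the identity on the homology groups considered below.  This
has two consequences.  First, the pointwise stabilizer of a finite-dimensional
subspace includes into $O$ by a homology isomorphism.  Second, orthogonal sum,
followed by an identification $V\oplus V\cong V$, makes
\[\cA=\bigoplus_{p\text{ even}}H_*(O;\Lambda^pV)\]
a graded-commutative algebra.

\subsection{Homology with coefficients in exterior powers}

For each partition of $\{1,\ldots,p\}$ into pairs, the inner product gives a
contraction $V^{\otimes_\Q p}\to\R^{\otimes_\Q p/2}$.  Together these give a map
$c$ from $V^{\otimes_\Q p}$ to the direct sum $N_p$ of their targets.

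\begin{lemma}\label{lem:contract}
  The map $c$ induces an isomorphism
  $H_*(O;V^{\otimes_\Q p})\to H_*(O;\Q)\otimes_\Q N_p$.
\end{lemma}

\begin{proof}
  Let $Y=\tilde\R[S^1]^{\oplus p}$, where $S^1$ is the simplicial circle, so
  that $V\otimes Y=(BV)^p$.  Let $G\subseteq Y\otimes Y$ be the simplicial group
  of symmetric tensors, and let $G^+$ be the submonoid of positive semidefinite
  ones.  In each simplicial degree, the Gram map $V\otimes Y\to G^+$ is the
  quotient by $O$, and every stabilizer includes into $O$ by a homology
  isomorphism.  Hence the map from the homotopy orbits of $O$ on $(BV)^p$ to
  $BO\times G^+$ is a homology isomorphism.

  The simplicial commutative monoid $G^+$ is connected and has group completion
  $G$, so $G^+\simeq G$.  The diagonal blocks of $G$ are contractible, because
  the flip has degree $-1$ on $S^1\wedge S^1$.  Thus
  $G\simeq\prod_{i<j}K(\R,2)$.  The $(i,j)$-component of $(BV)^p\to G$ is the cup
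  product, under the inner product, of the $i$-th and $j$-th tautological
  classes in $H^1((BV)^p;V)$.

  All these maps commute with scaling by $(\Q^\times)^p$.  The part of weight
  $(1,\ldots,1)$ in rational homology is $V^{\otimes_\Q p}$ for $(BV)^p$ and
  $N_p$ for $G$, and both lie in degree $p$.  By the description above, the map
  between them is $c$, up to a sign on each summand.  In this weight the two
  Serre spectral sequences over $BO$ have a single row, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:stable}
  There is an isomorphism of algebras
  \[\cA\cong H_*(O;\R)\otimes
    \Lambda(\Omega^1\oplus\Omega^3\oplus\Omega^5\oplus\cdots),\]
  in which $\Omega^i\subseteq H_i(O;\Lambda^2V)$.  If $g$ is the rotation by
  $\alpha$ in the plane of $e_1,e_2$, then the class of
  $g\otimes(e_1\wedge e_2)$ in $H_1(O;\Lambda^2V)=\Omega^1$ is a fixed nonzero
  multiple of $\eta(\alpha)$.
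\end{proposition}

\begin{proof}
  The map $c$ commutes with permutations and is linear over
  $\R^{\otimes_\Q p}$.  The chain complex $C_*(O;V^{\otimes_\Q p})$ is free over
  this ring.  Taking the derived tensor product with $\R$ in
  Lemma~\ref{lem:contract} gives
  \[H_*(O;V^{\otimes p})\cong H_*(O;\R)\otimes\bigoplus_{\text{pairings}}
    \Tor_*^{\R\otimes_\Q\R}(\R,\R)^{\otimes p/2}.\]
  This is compatible with products, since contractions between orthogonal
  summands vanish.  By the Hochschild--Kostant--Rosenberg theorem,
  $\Tor_i^{\R\otimes_\Q\R}(\R,\R)=\Lambda^i(I/I^2)=\Omega^i$, where $I$ is the
  kernel of $\R\otimes_\Q\R\to\R$.  The flip acts on this group by $(-1)^i$.
  Passing from $V^{\otimes p}$ to $\Lambda^pV$ therefore leaves the free
  graded-commutative algebra on the $\Omega^i$ with $i$ odd.

  For $p=2$, the isomorphism in degree $1$ is the connecting map of
  $I\cdot(V\otimes_\Q V)\to V\otimes_\Q V\to V\otimes V$, followed by the trace
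  to $I/I^2$.  The trace of $(g-1)(e_1\otimes e_2-e_2\otimes e_1)$ is
  $2(\sin\alpha\otimes\cos\alpha-\cos\alpha\otimes\sin\alpha)$, which represents
  $\pm2\eta(\alpha)$.
\end{proof}

\subsection{Coinvariants of balanced fans}

\begin{theorem}\label{thm:stable}
  The map $\bigoplus_nZ_{2n}(V)_O\to\R\otimes\cS$ induced by the inclusions
  $Z_{2n}\subseteq T^{2n}_{2n}$ is injective.  Its image $B$ is a subalgebra,
  and $B_1$ is the kernel of $\eta:\R\otimes\cS_1\to\Omega^1$.  If the elements
  $x_a\in\R\otimes\cS_1$ map under $\eta$ to a basis of $\Omega^1$, then
  $\R\otimes\cS$ is the polynomial ring over $B$ on the $x_a$.
\end{theorem}

Such $x_a$ exist, because $\eta(\alpha)=d(\sin\alpha)/\cos\alpha$.

\begin{proof}
  By Proposition~\ref{prop:lusztig} there is a spectral sequence
  \[E^1_{j,i}=H_i(O;T^m_j(V))\ \Longrightarrow\ H_{i+j-m}(O;Z_m(V)).\]
  We call $i+j-m$ the \emph{level}.  Summed over all even $m$, the spectral
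  sequence is multiplicative under orthogonal sum.  Put
  $\cL_j=H_*(O(j);\cF(\R^j))$ and $\cL=\bigoplus\cL_j$.  The central element
  $-1$ shows that $\cL_j=0$ for odd $j$.  The level of a class in $\cL$ is its
  homological degree, so the part of level $0$ is $\R\otimes\cS$.

  We have $T^m_j(V)=\bigoplus_W\cF(W)\otimes\Lambda^{m-j}W^\perp$.  By Shapiro's
  lemma and the K\"unneth formula, multiplication $\cL\otimes\cA\to E^1$ is an
  isomorphism.  Hence $d^1=0$, and $d^2$ is an $\cA$-linear derivation.  By
  Proposition~\ref{prop:stable}, $\cA=\Lambda(\Omega^1)\otimes\cA'$.  Here
  $\Omega^1$ has level $-1$, while $\cA'$ is the sum of $\R$ and terms of
  positive level.  Let $\bar d$ be the differential that $d^2$ induces on the
  quotient $\cL\otimes\Lambda(\Omega^1)$.

  To compute $\bar d$ on $\R\otimes\cS_1$, compare with the spectral sequence
  for $O(2)$ acting on $T^2(\R^2)$.  Since $\partial([v][gv])=[gv]-[v]$, there
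  $d^2$ sends the arc from $v$ to $gv$ to $\pm g\otimes(e_1\wedge e_2)$.  By
  Proposition~\ref{prop:stable}, $\bar d$ is a nonzero multiple of $\eta$ on
  $\R\otimes\cS_1$.  So the elements $\omega_a=\bar dx_a$ are a basis of
  $\Omega^1$.

  Write $\bar d=\sum\omega_a\partial_a$.  The $\partial_a$ are derivations of
  $\cL$, and they commute because $\bar d^2=0$.  They lower $j$, almost all of
  them kill any given element, and $\partial_ax_b=\delta_{ab}$.  Taylor's
  formula now shows that $\cL$ is the polynomial ring on the $x_a$ over
  $\cL'=\bigcap\ker\partial_a$.  Thus $\cL\otimes\Lambda(\Omega^1)$ is a
  polynomial de Rham complex, and its homology is $\cL'$.

  Filter $E^2$ by the level of the factor $\cA'$.  For fixed $m$ and fixed total
  level this filtration is finite, and the associated graded differential is
  $\bar d\otimes1$.  So $E^3$ is a subquotient of $\cL'\otimes\cA'$.  It follows
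  that $E^3$ vanishes in negative levels, and that in level $0$ it is confined to
  the last column $j=m$.  On that column, in level $0$, we have $d^2=\bar d$ for
  degree reasons.  Hence the edge map identifies $\bigoplus_mZ_m(V)_O$ with the
  level $0$ part of $\cL'$.  All the assertions follow.
\end{proof}

\section{The Euclidean Dehn complex}\label{sec:euclid}

We now combine the two previous sections.  By Corollary~\ref{cor:stability},
the map $Z_m(\R^d)_{O(d)}\to Z_m(\R^\infty)_O$ is bijective for $d\ge m+2$ and
surjective for $d=m+1$.  By Corollary~\ref{cor:dict} and
Theorem~\ref{thm:stable}, this means that
\begin{equation}\label{eq:key}
  D_q:\cP^q(E^{q+2n})\to B_n^\vee\quad
  \text{is bijective for $q\ge2$ and surjective for $q=1$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main:a}(1) and (2)]
  By Zylev's theorem \cite[Chapter 1]{sah}, two polytopes are scissors congruent
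  exactly when their classes in $\cP(E^d)$ agree.  If $d$ is even, then
  $\cP^q(E^d)$ is nonzero only for even $q\ge2$, and $D_q$ vanishes on the other
  weights.  So (1) follows from \eqref{eq:key}.  If $d$ is odd, then
  $D_{q+1}(P\times[0,1])=D_q(P)$ by Corollary~\ref{cor:dict}.  So (2) follows
  from (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:b}]
  The faces of $\angle(F,P)$ are the $\angle(F,G)$ with $G\supseteq F$, and the
  angle of $\angle(F,P)$ along $\angle(F,G)$ is $\angle(G,P)$.  Hence the
  coproduct of $D_q(P)$ is $\sum_GD_q(G)\otimes[\angle(G,P)]$.  In other words,
  $D_q$ is a map of comodules.  For $\dim G=q+2$ we have
  $D_q(G)\in B_1^\vee=\ker\eta$, since $\vee$ is $-1$ on $\cS_1$.  Therefore
  $\nabla$ kills $B^\vee$.

  Because the coproduct is multiplicative, $\nabla$ is a derivation on
  $\R\otimes\cS$.  Applying $\vee$ to Theorem~\ref{thm:stable} shows that
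  $\R\otimes\cS=B^\vee[x_a]$, and the $\nabla x_a$ form a basis of $\Omega^1$.
  So $(\Omega^\bullet\otimes\cS,\nabla)$ is, up to signs, the de Rham complex of
  a polynomial ring over $B^\vee$.  It is thus a resolution of $B^\vee$.
  Together with \eqref{eq:key}, this gives the exact sequences.

  By coassociativity, $\nabla$ is a map of right comodules.  The cobar complex
  is an exact functor of the comodule, and for a cofree comodule
  $M_0\otimes\cS$ its only homology is $M_0$, at the first term.  Number the
  terms from $0$.  The resolution shows that the cobar complex of $B^\vee$ has
  homology $\Omega^i$ at term $i$, lying in grading $i$.  By \eqref{eq:key}, the
  weight $q$ summand of $\cP_*(E^{2n})$ is the part of this cobar complex in
  grading $n-q/2$.  Summing over $q=2,4,\ldots,2n$ finishes the proof.
\end{proof}

\section{Algebraic polytopes}\label{sec:alg}

Let $k=\bar\Q\cap\R$.  This field is real closed, so $\Spin(d,k)$ and
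$\Spin(d,1;k)$ map onto $SO(d,k)$ and $SO^+(d,1;k)$ with finite kernel.  The
rational homology of these groups is therefore a colimit over number fields
$L\subset k$, to which the following theorem applies.

\begin{theorem}\label{thm:by}
  Let $G$ be a simply connected semisimple group over a number field $L$, and let
  $G_\infty=G(L\otimes_\Q\R)$.  Restriction from continuous cohomology
  $H_c^*(G_\infty;M)\to H^*(G(L);M)$ is an isomorphism
  \begin{enumerate}
  \item for $M=\R$ \textup{(Borel--Yang \cite{borelyang})};
  \item for every finite-dimensional representation $M$ of $G_\infty$, if $G$ is
    anisotropic over $L$ \textup{(\cite[Chapter XIII, \S3]{bw}; see also
      \cite{bfg})}.
  \end{enumerate}
\end{theorem}

The general case of this statement follows from the almost absolutely simple one
by restriction of scalars and the K\"unneth formula.

\subsection{Euclidean geometry}

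\begin{proof}[Proof of Theorem~\ref{main:a}(3)]
  Let $p$ be even with $0<p<b$.  At the given real place of $L$ the group
  $\Spin(b)$ is compact, and it has no invariants in $\Lambda^p\R^b$.  So
  Theorem~\ref{thm:by}(2) gives $H_*(O(b,k);\Lambda^pk^b)=0$.  For odd $p$ the
  same vanishing follows from the central element $-1$.  By Shapiro's lemma,
  $H_*(O(d,k);T^m_j(k^d))=0$ for $j<m<d$.  Proposition~\ref{prop:lusztig} now
  gives, for even $m<d$,
  \[Z_m(k^d)_{O(d,k)}\cong T^m_m(k^d)_{O(d,k)}=k\otimes\cS_{m/2}(k),\]
  where $\cS(k)$ is defined using polytopes and isometries over $k$.

  The map $\cS(k)\to\cS$ is injective.  Indeed, a relation in $\cS$ among
  simplices defined over $k$ involves finitely many further vectors and
  matrices, subject to polynomial equations and inequalities over $k$.  By
  Tarski's principle they can be chosen over $k$.

  The hypothesis on the normals places $h_m(P)-h_m(Q)$ in
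  $\R\otimes_kZ_m(k^d)$.  If $D_{d-m}(P)=D_{d-m}(Q)$, then the image of this
  element in $\R\otimes\cS_{m/2}(k)$ is zero.  So it already vanishes in the
  $O(d,k)$-coinvariants.  Corollary~\ref{cor:dict} and Zylev's theorem complete
  the proof.
\end{proof}

\subsection{Spherical and hyperbolic geometry}

Let $X=X^d$ be as in Theorem~\ref{main:c}, and put $M(X)=H_d(I(X);\Q^\sigma)$.

\begin{lemma}\label{lem:range}
  $H_i(I(X);\Q^\sigma)=0$ for $i<d$ and for $i=d+1$.  If $d=2n-1$ then
  $M(X)\cong(K_{2n-1}(\bar\Q)\otimes(\Q^\sigma)^{\otimes n})^\pm$, with the sign
  as in Theorem~\ref{main:c}.  The group $M(\cH_k^{2n})$ is one-dimensional, and
  the volume class is nonzero on it.
\end{lemma}

\begin{proof}
  The case $d=0$ is trivial.  For $d=1$ the orientation-preserving isometries
  form an abelian group $\Gamma$, namely the elements of $\bar\Q^\times$ of
  absolute value $1$ or the positive elements of $k$.  The twisted homology is
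  the odd part of $\Lambda(\Gamma_\Q)$, and the claims follow.

  Let $d\ge2$, and let $G$ be the spin group over $\Q$ of the form defining $X$.
  The twisted homology is the part of $H_*(G(k);\Q)$ on which a reflection acts
  by $-1$; call this part \emph{odd}.  By Theorem~\ref{thm:by}(1), $H^*(G(L);\R)$
  is the tensor product, over the infinite places of $L$, of the cohomology of
  the compact dual symmetric spaces.  These are as follows.
  \begin{itemize}
  \item At a real place the compact dual is a point in the spherical case.  In
    the hyperbolic case it is $S^d$, and its top class is the volume class,
    which is odd.
  \item At a complex place it is $\Spin(d+1)$.  For even $d$ there are no odd
    classes.  For odd $d$ the cohomology is generated by invariant classes and by
    one odd class $\varepsilon$ of degree $d$, pulled back from $S^d$.
  \end{itemize}
  There are no classes of degree $1$, so the vanishing follows.

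  If $d$ is even, the odd part in degree $d$ has a basis indexed by the real
  places of $L$.  Each real place other than the given one becomes complex in
  some $L(\sqrt a)\subset k$.  So only the given place survives in the limit.

  Now let $d=2n-1$.  Write $M_L$ for the odd part of $H_d(G(L);\Q)$.  We claim
  that $M_L\cong M_{L(i)}^+$.  A complex place of $L$ splits into two conjugate
  places of $L(i)$, so only the real places need attention.  In the spherical
  case conjugation is the Cartan involution, and it sends $\varepsilon$ to
  $-\varepsilon$.  In the hyperbolic case it differs from the Cartan involution
  by a reflection, so it fixes $\varepsilon$.  Moreover $\varepsilon$ then
  restricts nontrivially to $G(\R)$, because the map of compact duals
  $S^d\to SO(d+1)$ has degree $\pm2$ when followed by the projection to $S^d$.
  This proves the claim, and hence $M(X)\cong M_{\bar\Q}^+$.

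  Let $\iota:SL_n\to G$ be the embedding over $\Q(i)$ given by a pair of
  complementary maximal isotropic subspaces, as in \cite[\S5]{cz}.  It pulls
  $\varepsilon$ back to the top exterior generator of $H^*(SU(n))$.  By
  Theorem~\ref{thm:by}(1), the primitive part of $H_{2n-1}(SL_n(\bar\Q);\Q)$
  therefore maps isomorphically both to $M_{\bar\Q}$ and to
  $K_{2n-1}(\bar\Q)_\Q$.  The complex conjugate of $\iota$ differs from $\iota$
  by an isometry of determinant $(-1)^n$ in the spherical case and $(-1)^{n-1}$
  in the hyperbolic case.  This gives the stated eigenspaces.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:c}]
  We use the building $F^X$ of \cite[\S1]{cz}, whose simplices other than the
  basepoint are the flags $U_0\subseteq\cdots\subseteq U_i=X$ of nonempty
  subspaces.  Its reduced homology lies in degree $d$.  Put
  $\Pi_i(X)=H_i(I(X);\tilde H_d(F^X)\otimes\Q^\sigma)$, so that
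  $\Pi_0(X)=\cP(X)_\Q$.  The constant flag gives a map $S^0\to F^X$, and this
  induces $\theta:M(X)\to\cP(X)_\Q$ \cite[\S6]{cz}.

  Filter $F^X$ by the codimension $j$ of $U_0$.  For $j>0$ the $j$-th quotient
  is the wedge, over the subspaces $U$ of codimension $j$, of the reduced joins
  of $S^0$ with $F^{U^\perp}$.  We obtain a spectral sequence in which
  \[H_a(I(X^{d-j});\Q^\sigma)\otimes_\Q\Pi_b(S^{j-1}_k)
    \quad\text{contributes to}\quad\Pi_{a+b-(d-j)}(X),\]
  where $\Pi_*(S^{-1}_k)$ is $\Q$ in degree $0$.  The terms with $j$ odd vanish
  because of the central element $-1$.  By Lemma~\ref{lem:range}, nothing
  contributes in negative degrees.  The only terms that can contribute to
  $\Pi_1(X)$ are the $M(X^{d-j})\otimes_\Q\Pi_1(S^{j-1}_k)$ with $j-1<d$.  By
  induction on the dimension, these terms and $\Pi_1(X)$ all vanish.  So
  $\cP(X)_\Q$ has a filtration with quotients $M(X^{d-j})\otimes\cS_{j/2}(k)$.
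  In particular $\theta$ is injective.

  The derived Dehn invariant of \cite[\S2]{cz} for faces of codimension $j$
  collapses stage $j-1$ of the filtration.  On the $j$-th quotient it is induced
  by the maps $S^0\to F^U$, so it acts there by $\theta\otimes1$.  Choose linear
  left inverses $\pi$ to the maps $\theta$.  The coaction followed by
  $\pi\otimes1$ is a map of comodules
  \[\bigoplus_d\cP(X^d)_\Q\to\bigoplus_dM(X^d)\otimes\cS(k).\]
  It is triangular for the filtration, with identities on the diagonal, so it is
  an isomorphism.  The comodule is thus cofree.  Hence the only homology of the
  Dehn complex is $\ker D=\theta(M(X))$.  The remaining statements follow from
  Lemma~\ref{lem:range}, since in the hyperbolic case $\vol\circ\,\theta$ is the
  volume class \cite[\S5]{cz}.
\end{proof}

\section{Proof of Theorem~\ref{thm:conn}}\label{sec:proof}

No inner product is used in this section.  A decomposition $V=V_1\oplus V_2$
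gives a chain map
\[C^a(V_1)\otimes C^b(V_2)\to C^{a+b}(V),\]
defined by extending covectors by zero and multiplying in
$A(V)\otimes A(V^*)\otimes\Lambda V$.  We regard $T^m(V)$ as the subcomplex of
$C^m(V)$ on which $W'=V$.  Note that $C^0(V)=A(V^*)$ is acyclic for $V\ne0$.

We first show that any homology in degree $d-2$ is spanned by products.  We then
show that these products vanish.

\subsection{Projecting along a vector}

Write $V=\bar V\oplus\R e$.  For $\lambda\in\bar V^*$, let $t^\lambda$ be the
shear which fixes $e$ and sends $v\in\bar V$ to $v+\lambda(v)e$.  In this way
the group ring $\R[\bar V^*]$ acts on $C^m(V)$.

Let $C'\subseteq C^m(V)$ be the subcomplex of summands with $e\in W'$.  Inside
$C'$, the elements with coefficients in $e\wedge\Lambda V$ form a subcomplex,
which is contracted by multiplication by $[e]$.  Call the quotient $\bar C$, so
that $H_*(C')=H_*(\bar C)$.  A subspace of $V$ not containing $e$ is the graph
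of a linear function on a subspace $W\subseteq\bar V$.  Hence
\[\bar C=\bigoplus_{W\subseteq W'\subseteq\bar V}
  \R[W^*]\otimes C^m(\bar V)_{W,W'}.\]
Its differential is that of $C^m(\bar V)$, combined with restriction of linear
functions.  In the same way, $T^m(V)$ is quasi-isomorphic to the part $\bar T$
of $\bar C$ on which $W'=\bar V$.  Applying this to $U\oplus\R e$, for a
subspace $U\subseteq\bar V$ of dimension $u$, we obtain an identification
\begin{equation}\label{eq:affine}
  Z_u(U\oplus\R e)=\{p\in\R[U^*]\otimes\cF(U):\partial p=0\}.
\end{equation}

The map $\delta_U$ of (S3), together with the isomorphism
$\det U\wedge\Lambda\bar V\cong\det U\otimes\Lambda(\bar V/U)$, gives maps
\[\delta_U:C^m(\bar V)\to\cF(U)\otimes C^{m-u}(\bar V/U)\qquad\text{and}\qquad
  \delta_U:\bar C\to\R[U^*]\otimes\cF(U)\otimes C^{m-u}(\bar V/U).\]
The second one also restricts linear functions to $U$.  On monomials one checks
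that
\[\delta_U\partial=(-1)^u(1\otimes\partial)\delta_U
  \qquad\text{and}\qquad
  (\delta_{U'}\otimes1)\delta_U=(1\otimes\delta_{U/U'})\delta_{U'}
  \quad\text{for }U'\subseteq U.\]
Let $\Fil^u\subseteq\bar C$ be the subcomplex killed by all $\delta_U$ with
$\dim U<u$.  By considering the summands of an element with $\dim W$ maximal, we
see that $\Fil^{m+1}=0$.

\begin{lemma}\label{lem:split}
  Choose a complement $U^c$ in $\bar V$ for each $U\subseteq\bar V$.
  Multiplication is an isomorphism of complexes
  \[\bigoplus_{U\subseteq\bar V}Z_{\dim U}(U\oplus\R e)\otimes
    C^{m-\dim U}(U^c)\to\bar C.\]
  The summands with $\dim U\ge u$ make up $\Fil^u$.  For $\dim U=u$, the
  restriction of $\delta_U$ to $\Fil^u$ is the projection to the summand indexed
  by $U$.  The same statements hold with $T$ in place of $C$.
\end{lemma}

\begin{proof}
  Let $y\in\Fil^u$ and $\dim U=u$.  For every hyperplane $U'\subset U$ we have
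  $(\delta_{U'}\otimes1)\delta_Uy=0$.  Up to sign, these $\delta_{U'}$ are the
  components of $\partial$ on $\R[U^*]\otimes\cF(U)$.  By \eqref{eq:affine}, the
  maps $\delta_U$ therefore give an injection
  \[\Fil^u/\Fil^{u+1}\to\bigoplus_{\dim U=u}Z_u(U\oplus\R e)\otimes
    C^{m-u}(\bar V/U).\]
  Conversely, let $p\in Z_u(U\oplus\R e)$ and $x\in C^{m-u}(U^c)$.  For
  $U_1\subsetneq U$ the last factor of $\delta_{U_1}p$ lies in
  $Z_{u-\dim U_1}(U/U_1)=0$, so $\delta_{U_1}p=0$.  Now $\delta_{U'}(px)$ can be
  nonzero only if $U'=U_1\oplus U_2$ with $U_1\subseteq U$ and
  $U_2\subseteq U^c$.  In that case it is, up to signs, the product of
  $\delta_{U_1}p$ and $\delta_{U_2}x$.  So it vanishes unless $U'\supseteq U$.
  Thus $px\in\Fil^u$, and its image under the injection is $p\otimes x$.  The
  lemma follows, and the argument applies unchanged to $\bar T$.
\end{proof}

The statement for $T$ proves Proposition~\ref{prop:lusztig}, by induction on $d$
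and over any field.

\subsection{Finite differences}

Write $\Delta_e$ for the difference operator
$(\Delta_e\psi)(v)=\psi(v+e)-\psi(v)$.  For $M\ge2$ the element
$\Delta_e^Mr(v)$ is a balanced fan.

\begin{lemma}\label{lem:diff}
  Let $\dim V_1=u+1$, with $u\geq 1$, and let $M\ge2$.  Then $Z_u(V_1)$ is
  spanned by the products $\prod_{i=1}^u\Delta_e^Mr(v_i)$ with
  $e,v_1,\ldots,v_u\in V_1$.
\end{lemma}

\begin{proof}
  Let $\phi$ be a linear functional on $Z_u(V_1)$ which kills these products.
  Let $J$ be the augmentation ideal of the group ring $\R[V_1]$, and extend
  $t^v\mapsto r(v)$ to a linear map $\rho$ on $\R[V_1]$.  Then
  $\rho(J^2)=Z_1(V_1)$.  For $x_i\in J^2$ put
  $\Phi(x_1,\ldots,x_u)=\phi(\rho(x_1)\cdots\rho(x_u))$.  By
  Corollary~\ref{cor:dict}(4), it suffices to show that $\Phi=0$.  This is the
  case $j=0$ of the following statement.
  \begin{itemize}
  \item[$(*_j)$] Let $x_{j+1},\ldots,x_u\in J^2$, and let $\Xi$ be a finite set
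    of prime ideals different from $J$.  Then there is an $f\in J^2$, lying in no
    member of $\Xi$, such that $\Phi(x_1,\ldots,x_u)=0$ whenever
    $x_1,\ldots,x_j$ are multiples of $f$.
  \end{itemize}
  For $j=u$ take $f=(t^e-1)^M$, with $e$ outside the proper subgroups
  $\{v:t^v-1\in\mathfrak p\}$ for $\mathfrak p\in\Xi$.  Such an $e$ exists by
  B.~H.~Neumann's lemma, because $V_1$ has no proper subgroup of finite index.

  Assume $(*_j)$, and fix $x_j,\ldots,x_u$ and $\Xi$.  Let $\mathcal G$ be the
  set of all $f$ which satisfy $(*_j)$ for $x_{j+1},\ldots,x_u$ and $\Xi$.  By
  enlarging $\Xi$ we see that $J$ is the only prime containing $\mathcal G$.
  Choose a finitely generated subgroup $\Gamma\subset V_1$, with augmentation
  ideal $J_\Gamma$, such that $x_j\in J_\Gamma^2$.  Then
  $J_\Gamma^n\subseteq(f_1,\ldots,f_l)$ for some $n\geq 2$ and some
  $f_1,\ldots,f_l\in\mathcal G$.  Put $f=f_1\cdots f_l$, which lies in no member
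  of $\Xi$.

  Let $x_1,\ldots,x_{j-1}$ be multiples of $f$.  As a function of its $j$-th
  argument, $\Phi$ then vanishes on each ideal $(f_i)$, and hence on
  $J_\Gamma^n$.  It also factors through $Z_1(V_1)$.  Extend it linearly to
  $T_1^1(V_1)$, and let $\psi(v)$ be its value on $r(v)$.  All $n$-th
  differences of $\psi|_\Gamma$ vanish, so $\psi|_\Gamma$ is a polynomial on the
  free abelian group $\Gamma$.  Since $\psi(2v)=2\psi(v)$, this polynomial is
  linear.  So it kills $J_\Gamma^2$, and in particular it kills $x_j$.  This
  proves $(*_{j-1})$.
\end{proof}

\subsection{The induction}

We prove Theorem~\ref{thm:conn} by induction on $d$.  It is vacuous for
$d\le1$.

\emph{Step 1: reduction to products.}  Apply (S2) to the hyperplane
$(\R e)^\circ\subset V^*$.  It shows that $C^m(V)/C'$ is the sum of the
complexes $C^m(H)$, shifted up by one, over the hyperplanes $H$ not containing
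$e$.  By induction this quotient has no homology in degrees $\le d-2$.  So
$H_j(\bar C)=H_j(C')$ maps onto $H_j(C^m(V))$ for $j\le d-2$.  By
Lemma~\ref{lem:split} and induction, $H_j(\bar C)=0$ for $j\le d-3$.  It remains
to show that $N=H_{d-2}(C^m(V))$ vanishes.

Let $N_u\subseteq N$ be the span of the classes of all products $p\kappa$ of the
following kind: $V=V_1\oplus V_2$ is any decomposition with $\dim V_1=u'+1$ and
$u'\ge u$, the element $p$ lies in $Z_{u'}(V_1)$, and $\kappa$ is a cycle of
degree $\dim V_2-1$ in $C^{m-u'}(V_2)$.  Each $N_u$ is stable under $GL(V)$.  By
Lemma~\ref{lem:split}, a cycle of degree $d-2$ in $\Fil^u$ has its class in
$N_u$.  In particular $N=N_0$.  Products with $u'=0$ or $u'=m$ are boundaries,
because $C^0$ is acyclic.  So $N=N_1$ and $N_m=0$.

It now suffices to prove $N_u=N_{u+1}$ for $1\le u<m$.  Fix $V_1$, $V_2$ and
$\kappa\neq0$ as above, with $u'=u$, and put
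\[Y=\{p\in Z_u(V_1):[p\kappa]\in N_{u+1}\}.\]
This subspace is stable under $GL(V_1)$, and we must show that it is all of
$Z_u(V_1)$.  Choose a basis $e,v_1,\ldots,v_u$ of $V_1$.  Let $U$ be the span of
the $v_i$, and put $\bar V=U\oplus V_2$, $U^c=V_2$ and
$s=r(v_1)\cdots r(v_u)\in\cF(U)$.

\emph{Step 2: a cycle $\tau\in C^m(\bar V)$ with $\delta_U\tau=s\otimes\kappa$.}
Write $\kappa=\sum\kappa_\nu$, with each $\kappa_\nu$ a nonzero monomial in a
summand $(W_\nu,W'_\nu)$.  Since $m>u$, each $W_\nu'$ is nonzero.  Choose
vectors $b_\nu\in W'_\nu$, all in one open half-space of $V_2$.  For
$b\in V_2$, let $\gamma_i(b)$ be the automorphism of $\bar V$ which sends $v_i$
to $v_i+b$ and fixes $V_2$ and the other $v_l$.  These automorphisms commute.
Put
\[\tau=\prod_{i,\nu}\big(\gamma_i(b_\nu)-1\big)^2\,(s\kappa).\]

The boundary of $s\kappa$ is a sum of terms
$\pm r(v_1)\cdots v_i\cdots r(v_u)\,\kappa_\nu$.  The transvection
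$\gamma_i(b_\nu)$ fixes every vector and covector symbol in such a term, and
$(\gamma_i(b_\nu)-1)^2=0$ on $\Lambda\bar V$.  Hence $\partial\tau=0$.

Expanding the product writes $\tau$ as a combination of the elements
$\gamma_1(a_1)\cdots\gamma_u(a_u)(s\kappa)$ with $a_i\in V_2$.  By the choice of
half-space, the term with all $a_i=0$ has coefficient $1$.  In any other term,
fewer than $u$ of the vector symbols lie in $U$.  Hence
$\delta_U\tau=s\otimes\kappa$.

\emph{Step 3: elements of $Y$.}  Regard $\tau$ as a cycle in $C'$, by
multiplying it by $1\in C^0(\R e)$.  As $1$ is a boundary, $\tau$ is a boundary
in $C^m(V)$.  So is $f\tau$ for every $f\in\R[\bar V^*]$.

Let $U_1,\ldots,U_l$ be the finitely many subspaces other than $U$, of dimension
at most $u$, for which $\delta_{U_j}\tau\ne0$.  Choose $\lambda_j\in\bar V^*$
vanishing on $U_j$ but not on $U$.  For arbitrary real numbers $c_j$ put
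\[f=\prod_j\big(t^{c_j\lambda_j}-1\big).\]
In $\bar C$ we have $\delta_{U'}(f\tau)=f|_{U'}\otimes\delta_{U'}\tau$ for all
$U'$.  Among the $U'$ of dimension at most $u$, this can be nonzero only for
$U'=U$.  By Lemma~\ref{lem:split}, the element $p=f|_U\otimes s$ lies in
$Z_u(V_1)$, in the sense of \eqref{eq:affine}, and $f\tau-p\kappa$ is a cycle in
$\Fil^{u+1}$.  Therefore $p\in Y$.

\emph{Step 4: conclusion.}  Let
$\mathfrak a=\{f\in\R[U^*]:f\otimes s\in Y\}$.  Since $Y$ is stable under
shears, $\mathfrak a$ is an ideal.  It is also stable under the group of
diagonal matrices in the basis $v_1,\ldots,v_u$, as these only rescale $s$.

Let $\mathfrak p$ be a prime containing $\mathfrak a$.  Let
$\Lambda_{\mathfrak p}\subseteq U^*$ be the subspace of those $\lambda$ with
$t^{c\lambda}-1\in\mathfrak p$ for all real $c$.  By Step 3, for each diagonal
$g$ there is a $j$ with $g(\lambda_j|_U)\in\Lambda_{\mathfrak p}$.  For each $j$
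this is a Zariski-closed condition on $g$, so one $j$ works for all $g$.  Since
$\lambda_j|_U\neq0$, it follows that $\Lambda_{\mathfrak p}$ contains a dual
basis vector $v_i^*$.  Thus $\prod_i(t^{v_i^*}-1)$ lies in every prime
containing $\mathfrak a$, and so its $M$-th power lies in $\mathfrak a$ for some
$M\ge2$.

Under \eqref{eq:affine}, this says that $\prod_i\Delta_e^Mr(v_i)\in Y$.  By
$GL(V_1)$-invariance, the same holds for every basis $e,v_1,\ldots,v_u$ of
$V_1$.  If these vectors are dependent then the product is zero, because it lies
in $Z_u$ of a space of dimension at most $u$.  Lemma~\ref{lem:diff} now gives
$Y=Z_u(V_1)$, which completes the proof of Theorem~\ref{thm:conn}.\qed

\end{document}
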